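\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\Hy}{\mathbb H}
\newcommand{\G}{\mathbf G}\newcommand{\HH}{\mathbf H}
\newcommand{\OO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\bc}{\mathrm{bc}}
\newcommand{\Nm}{\mathrm N}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}
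\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\len}{len}\DeclareMathOperator{\Ad}{Ad}

\title[Cycle complexity of base-change classes]{Cycle complexity of
base-change classes on arithmetic hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bergeron, \c{S}eng\"un and Venkatesh conjectured that the second homology of a
congruence cover of a fixed arithmetic hyperbolic $3$-manifold is spanned by
surfaces whose genus is polynomial in the volume. We prove this for the quadratic
base-change part of the homology of every closed arithmetic hyperbolic
$3$-manifold, including those that contain no totally geodesic surface. When there
are such surfaces we obtain explicit exponents. For principal congruence covers we
also give a subexponential bound on the whole of the homology.
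\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the size of the surfaces needed to span the second homology of
an arithmetic $3$-manifold. Fix a closed orientable arithmetic hyperbolic
$3$-manifold $M_0$, with invariant trace field $F$ and quaternion algebra $B$.
Bergeron, \c{S}eng\"un and Venkatesh proposed the following.

\begin{conj}[\cite{BSV}]\label{conj}
For some $C=C(M_0)$, the space $H_2(M,\R)$ of every congruence cover $M\to M_0$ of
volume $V$ is spanned by immersed surfaces of genus $\ll V^C$.
\end{conj}

The easy bound is exponential in $V$, and Brock and Dunfield \cite{BD} showed that
exponential growth does occur among general hyperbolic $3$-manifolds. The main
theorem of \cite{BSV} has two parts. The first is unconditional. It gives a
polynomial bound on the base-change part $H_2^{\bc}(M)$ of the homology when $M$ is
a principal congruence cover, $F$ is imaginary quadratic, and $B$ descends to $\Q$.
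The second treats some Bianchi manifolds, assuming the equivariant BSD and
Frey--Szpiro conjectures. We know of no case that has been settled since.

Our central result removes all the hypotheses from the first part. Base change here
means base change from a subfield of index two in $F$, up to twist; see
\S\ref{ss:bc}. If there is no such subfield we put $H_2^{\bc}=0$.

\begin{thm}\label{main}
For every $M_0$ there is a constant $C$ such that, for every congruence cover
$M\to M_0$ of volume $V$, the space $H_2^{\bc}(M)$ is spanned by immersed surfaces
of genus $\ll V^C$. In particular, Conjecture \ref{conj} holds for all congruence
covers whose cohomology is of base-change type.
\end{thm}

The essential new case is that in which $B$ does not descend. Then $M$ contains no
totally geodesic surface, whereas the proof in \cite{BSV} consists in selecting
suitable ones. Base-change classes nevertheless exist \cite{LaS}. For example, if
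$F=\Q(i)$ and $B$ is ramified at $3$ and $2+i$, the newform of weight $2$ and level
$15$ gives such classes.

When geodesic surfaces do exist we can name the exponent, which \cite{BSV} leaves
unspecified. Write $M(\mathfrak n)$ for the principal congruence manifold of level
$\mathfrak n\subset\OO_F$ (\S\ref{ss:covers}).

\begin{thm}\label{geodesic}
Suppose that $M_0$ contains an immersed closed totally geodesic surface, and write
$[F:\Q]=2d$. Then $H_2^{\bc}(M)$ is spanned by immersed totally geodesic surfaces of
area
\begin{itemize}
\item[(i)] $\ll_\eps V^{2/3+\eps}$ if $M=M(N)$ with $N\in\Z$;
\item[(ii)] $\ll_\eps V^{d+1+\eps}$ for an arbitrary congruence cover $M$.
\end{itemize}
\end{thm}

A much simpler argument says something about the remaining classes.

\begin{thm}\label{all}
For every $M_0$ and every principal congruence cover $M=M(\mathfrak n)$, the whole
of $H_2(M,\R)$ is spanned by immersed surfaces of genus at most
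$\exp(O_\eps(V^{1/3+\eps}))$.
\end{thm}

Together these results replace Conjecture \ref{conj}, in the torsion growth theorem
of \cite{BSV}, by a condition on Betti numbers.

\begin{cor}\label{torsion}
Let $M_i\to M_0$ be congruence covers with volumes $V_i\to\infty$. Assume
\begin{itemize}
\item[(i)] $\lim_{t\to0}\limsup_i V_i^{-1}\sum_{0<\lambda\le t}|\log\lambda|=0$,
where $\lambda$ runs over the spectrum of the Laplacian on $1$-forms of $M_i$;
\item[(ii)] $b_1(M_i)=o(V_i/\log V_i)$;
\item[(iii)] either $H_2^{\bc}(M_i)=H_2(M_i)$, or the $M_i$ are principal and
$H_2^{\bc}(M_i)$ has codimension $O(V_i^{2/3-\beta})$ for some $\beta>0$.
\end{itemize}
Then $V_i^{-1}\log\#H_1(M_i,\Z)_{\mathrm{tors}}\to 1/(6\pi)$.
\end{cor}

Conjecture \ref{conj} itself remains open. We prove no polynomial bound outside
$H_2^{\bc}$, and we do not treat noncompact manifolds.

\subsection{The role of totally geodesic surfaces}
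Base-change classes are theta lifts from a quaternion algebra $D$, which is split
exactly when $M_0$ has geodesic surfaces. In that case the theta series is the
generating series of Kudla and Millson \cite{KM}. Its Fourier coefficients are the
surfaces, and a Sturm bound shows that the first few suffice.

If $D$ is a division algebra there are no Fourier coefficients. We evaluate the
theta series at CM points instead and show that the resulting classes have almost
integral periods. The main point is that this can be checked one loop at a time. The
trace of a suitable loop $\gamma$ defines a quadratic extension that splits $D$, and
this produces a quadratic space on which $\gamma$ acts. The period along $\gamma$ is
then a value, at a fixed CM point, of a Kudla--Millson series for that space.

Several ingredients have precedents. The first part of \cite{BSV} makes an argument
of Harder, Langlands and Rapoport \cite{HLR} effective, and its second part contains
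the idea of choosing different generators for each prime to avoid denominators.
Prasanna \cite{Pra} proved integrality of quaternionic theta lifts by evaluating at
CM points. Li \cite{Li} and Raghunathan--Venkataramana \cite{RV} used theta forms to
obtain cohomology in the absence of geodesic hypersurfaces. Lemma \ref{period} is a
case of \cite{KM}, proved in the manner of Zwegers \cite{Zw}, and Lemma \ref{local}
is a crude version of Waldspurger's lattice model theorem \cite{Wal}.

Throughout, implied constants and the positive integer $C$ depend only on $M_0$ and
on auxiliary choices made once and for all. They may change from line to line.

\section{Relationship to torsion and the proof of Corollary \ref{torsion}}

Theorem 1.2 of \cite{BSV} obtains the limit from (i), (ii) and Conjecture
\ref{conj}. Its proof uses the conjecture only to show that $\log R_2(M_i)\le
o(V_i)$, where $R_2$ is the covolume of the integral lattice in $H_2$ for the
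harmonic metric. The harmonic norm of a surface is $O(\text{genus})$
\cite[Proposition 4.1]{BSV}. Choose a basis of $H_2^{\bc}$ from Theorem \ref{main}
and, if its codimension $b'$ is positive, complete it using Theorem \ref{all}.
Hadamard's inequality gives
\[
\log R_2\le O(b_1\log V)+O_\eps(b'V^{1/3+\eps}),
\]
which is $o(V)$ under (ii) and (iii).

\section{Bounding the genus and the proof of Theorem \ref{all}}

Lift a fixed triangulation of $M_0$ to a finite cover $M$. For $c\in H_1(M,\R)$ let
$\|c\|$ be the least $\ell^2$-norm of a simplicial cycle representing $c$. The dual
norm on $H^1(M,\R)$ is the least $\ell^2$-norm of a cocycle. We identify $H^1$ with
$H_2$ by Poincar\'e duality.

\begin{lem}\label{criterion}
Let $\mathcal Q$ be a family of positive semidefinite quadratic forms on
$H_1(M,\R)$. Suppose that for all $q\in\mathcal Q$ and $c\in H_1(M,\Z)$, the number
$q(c)$ is an algebraic integer whose conjugates have absolute value at most
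$R^2\|c\|^2$. Let $Z$ be the span of the integral classes on which every $q$
vanishes. Then the annihilator $Z^\perp\subset H_2(M,\R)$ is spanned by immersed
surfaces of genus $\ll V^{3/2}R$.
\end{lem}

\begin{proof}
For $\sigma\in\mathrm{Aut}(\C)$ extend $c\mapsto q(c)^\sigma$ to a complex-valued
quadratic form $q^\sigma$ on $H_1(M,\R)$. An integral zero of $q$ lies in the
radical of $q$, hence in that of $q^\sigma$. So $|q^\sigma(c)|\le R^2\|c\|^2$ also
holds for the quotient norm on $H_1/Z$. If $c\notin Z$ is integral, some $q(c)$ is a
nonzero algebraic integer, and so $c$ has quotient norm at least $1/R$.

By Banaszczyk's transference theorem \cite{Ban}, the dual lattice $Z^\perp\cap
H^1(M,\Z)$ contains a basis of $Z^\perp$ made of vectors of norm at most $b_1(M)R\ll
VR$. Each is represented by a real cocycle of $\ell^1$-norm $\ll V^{3/2}R$. Viewed as
a $2$-cycle in the dual cell decomposition, this cocycle bounds the Gromov norm of
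the class. By Gabai \cite[Corollary 6.18]{Gab} the class is carried by an embedded
surface whose components have total genus $\ll V^{3/2}R$. Join the components by
tubes.
\end{proof}

\subsection{Proof of Theorem \ref{all}}
Let $M$ be a regular cover of a fixed manifold, with group $G$, and let $r$ be the
largest degree of an irreducible character of $G$. The combinatorial Laplacian
$\square$ on $1$-chains is a matrix of fixed size over $\Z[G]$, of bounded operator
norm. Evaluate this matrix in the representation with character $\chi$, and write
its characteristic polynomial as $T^aQ_\chi(T)$ with $Q_\chi(0)\ne0$. Then $Q_\chi$
has degree $O(r)$, its roots are bounded algebraic integers, and
$Q_\chi^\sigma=Q_{\chi^\sigma}$.

Let $e_\chi$ be the central idempotent of $\chi$. For a cycle $c$ with harmonic part
$c_h$ we have
\[
\Big\langle Q_\chi(\square)\sum_{g\in G}\overline{\chi(g)}\,gc,\ c\Big\rangle
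=\frac{|G|}{\chi(1)}\,Q_\chi(0)\,\|e_\chi c_h\|^2 .
\]
Up to sign this is a positive semidefinite form on $H_1(M,\R)$. For integral $c$ the
left side is an algebraic integer, whose conjugates are obtained by conjugating
$\chi$. Lemma \ref{criterion} therefore applies with $Z=0$ and
$R^2=|G|e^{O(r)}$, and gives genus $\ll V^2e^{O(r)}$.

For $M=M(\mathfrak n)$ the group $G$ is a subgroup of $(\OO_B/\mathfrak
n\OO_B)^\times$. The irreducible representations of $(\OO_B/\mathfrak
p^a\OO_B)^\times$ have degree at most $\mathsf q^{a-1}(\mathsf q+1)$, where $\mathsf
q=|\OO_F/\mathfrak p|$; see \cite{Sta} if $B$ is split at $\mathfrak p$ and
\cite{Car} otherwise. Since $V\asymp|\OO_F/\mathfrak n|^3$, we get $r\ll_\eps
V^{1/3+\eps}$. \qed

\section{Arithmetic manifolds and theta classes}

\subsection{Congruence covers}\label{ss:covers}
The field $F$ has one complex place, and $B$ is a division algebra ramified at all
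real places. Fix a maximal order $\OO_B$. Let $\Gamma(\mathfrak n)$ be the group of
elements of norm one in $\OO_B$ that are $\equiv1\bmod\mathfrak n$, and put
$M(\mathfrak n)=\Gamma(\mathfrak n)\backslash\Hy^3$. Apart from the use of
$\Gamma(1)$, all levels are multiples of a fixed integer $N_0$, for which $M(N_0)$
is a manifold covering $M_0$. We shall enlarge $N_0$ finitely many times. Every
congruence cover of volume $V$ is covered by some $M(N)$ with $N\in\Z$ and $N\ll V$
\cite[Proposition 6.1.2]{LS}.

From now on $F$ has a subfield $k$ of index two. This subfield is unique and totally
real. Let $d$ be its degree, $\OO$ its ring of integers, $\A$ its ad\`ele ring, and
$v_0$ its place below the complex place of $F$. We write $\Nm$ and $\tr$ for the
norm and trace from $k$ to $\Q$. Put $\G=\mathrm{Res}_{F/k}\SL_1(B)$, and let
$K(N)=\prod_vK_v(N)$ be the closure of $\Gamma(N)$ in $\G(\A_f)$. The volume of
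$M(N)$ is $\asymp N^{6d}$.

\subsection{Base-change classes}\label{ss:bc}
Let $\cH=\varinjlim H^1(M(N),\C)$, viewed as a space of harmonic forms on $\Hy^3$.
The group $B^\times$ acts on it, preserving the volume-normalized $L^2$ product.
Consider the automorphic representations $\pi$ of $B^\times(\A_F)$ that are trivial
at the real places and whose component at the complex place is the representation of
$\mathrm{PGL}_2(\C)$ with nonzero $H^1$. Restriction to the identity component of
the ad\`elic quotient attaches to $\pi$ a subspace $\cH_\pi\subset\cH$, and these
subspaces span $\cH$.

We say that $\pi$ is of \emph{base-change type} if its Jacquet--Langlands transfer
is a twist of the base change of a cuspidal representation of $\GL_2(\A)$.
Equivalently, the $F/k$-conjugate of this transfer is its twist by a character
trivial on $\A^\times$. The latter condition is stable under $\mathrm{Aut}(\C)$, so
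the sum $\cH_{\bc}$ of the corresponding $\cH_\pi$ is defined over $\Q$. Let
$H^1_{\bc}(M)$ be the space of classes that pull back into $\cH_{\bc}$, and let
$H_2^{\bc}(M)$ be its Poincar\'e dual. This agrees with the definition in
\cite{BSV}. A covering $M'\to M$ maps $H_2^{\bc}(M')$ onto $H_2^{\bc}(M)$.

\subsection{The dual pair}
The corestriction of $B$ to $k$ has degree $4$ and exponent at most $2$. It is
therefore $\mathrm{End}_D(W)$, where $D$ is a quaternion algebra over $k$ and $W$ is
a free left $D$-module of rank two. We have $\mathrm{inv}_vD=\sum_{w|v}
\mathrm{inv}_wB$, so $D$ is split at all real places. If $M_0$ contains a closed
geodesic surface, then $k$ exists and $B$ descends to $k$ \cite[\S9.5]{MR}, so $D$
is split.

Each $b\in B$ gives an endomorphism $\hat b=b\otimes b$ of $W$, multiplicatively in
$b$, and $\hat t=\Nm_{F/k}t$ for $t\in F$. By \cite[\S15.B]{KMRT} there is a
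skew-Hermitian form $\mathsf h$ on $W$ for which the adjoint of $\hat b$ is
$\hat{\bar b}$, and $\G$ is the simply connected cover of $\SO(W,\mathsf h)$. Put
$\langle x,y\rangle=\mathrm{trd}\,\mathsf h(x,y)$. This is a symplectic form on the
$8$-dimensional $k$-space $W$, and the adjoint of $a\in D$ is $\bar a$. It is
preserved by $\G$ and by $\HH=\SL_1(D)$.

Fix a maximal order $\OO_D$ and an $\OO$-lattice $\cL\subset W$, stable under
$\OO_D$ and under all $\hat b$ with $b\in\OO_B$, such that
$\langle\cL,\cL\rangle\subset2\OO$. Let $\psi$ be the character of $\A/k$ with
$\psi_\infty(t)=e^{2\pi i\tr t}$. Duals of lattices are taken with respect to
$\psi$, and we do not distinguish a lattice from its ad\`elic completion.

Let $\cS=\cS_\infty\otimes\cS_f$ be the smooth vectors in the irreducible unitary
representation $\rho$ of the Heisenberg group of $W(\A)$, so that
$\rho(x)\rho(y)=\psi(\frac12\langle x,y\rangle)\rho(x+y)$. It carries the Weil
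representation $\omega$ of $\G(\A)\times\HH(\A)$ \cite{Kud}, and the theta
functional $\Theta$, which is invariant under rational points. Every decomposition
$W=U\oplus U'$ into rational Lagrangians identifies $\cS$ with the Schwartz space of
$U(\A)$, unitarily for the Tamagawa measure, in such a way that $\Theta$ becomes
summation over $U$.

Where $D$ splits we have $W_v=k_v^2\otimes U_v$ for a $4$-dimensional quadratic
space $U_v$, and $\G=\mathrm{Spin}(U_v)$. On functions on $U_v$, the group $\G$ then
acts linearly. The group $\HH=\SL_2$ acts through multiplication by
$\psi(b(x,x)/2)$, dilations, and the Fourier transform.

\subsection{Theta classes}\label{ss:theta}
Let $\cD\cong(\Hy^2)^d$ be the set of $J\in D\otimes\R$ with $J^2=-1$ for which
$\langle x,Jy\rangle$ has signature $(6,2)$ at $v_0$ and is positive at the other
real places. Given $J$, choose $s_0\in D\otimes\R$ with $s_0^2=1$ and $s_0J=-Js_0$.
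The fixed space $U_{s_0}\subset W\otimes\R$ is Lagrangian and is stable under
$\G_\infty$. On it, $(x,y)_J=\tr\langle x,Jy\rangle$ has signature $(4d-1,1)$. We
identify $\Hy^3$ with a sheet of $(z,z)_J=-1$ in the $v_0$-component, and
$\cS_\infty$ with the Schwartz space of $U_{s_0}$, using the self-dual measure. The
Kudla--Millson form is the $\cS_\infty$-valued closed $1$-form on $\Hy^3$
\[
\kappa_J(x)=e^{-\pi(x,x)_J}\,d_z\,\cE\big((x,z)_J\big),\qquad
\cE(t)=\sqrt2\int_0^te^{-2\pi u^2}du .
\]
It is $\G_\infty$-equivariant and has weight $2$ under each rotation group
$\exp(tJ_v)$. Up to a constant of modulus one, it depends only on $J$.

For $\varphi\in\cS_f^{K(N)}$ we obtain a closed $1$-form
$\theta_J(\varphi)=\Theta(\kappa_J\otimes\varphi)$ on $M(N)$. Let
$\cH_\theta\subset\cH$ be the span of the classes of all these forms.

Fix one $J$ and write $(x,y)=\langle x,Jy\rangle\in k\otimes\R$. The standard upper
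triangular element of $\HH_\infty=\SL_2(\R)^d$ that moves $i$ to $\tau=\xi+i\eta$
carries $\kappa_J$ to $\Nm(\eta)\kappa_\tau$, where
\begin{equation}\label{kappatau}
\kappa_\tau(x)=e^{\pi i\tr\tau(x,x)}\,d_z\,\cE\big(\sqrt{\eta_{v_0}}\,(x,z)\big).
\end{equation}
The $\bar\tau$-derivatives of $\kappa_\tau$ are differentials of equivariant
$\cS_\infty$-valued functions of $z$. So the periods of
$\Theta(\kappa_\tau\otimes\varphi)$ are holomorphic modular forms in $\tau$, of
parallel weight $2$. In the split case they can be written down.

\begin{lem}\label{period}
Let $U$ be any quadratic space over $k$, of signature $(3,1)$ at $v_0$ and $(4,0)$
at the other real places. Let $\gamma\in\SO(U)$ preserve a sheet of the hyperboloid,
let $z$ lie on that sheet, and let $\varphi$ be a $\gamma$-invariant Schwartz
function on $U(\A_f)$. Then
\[
f_{\gamma,\varphi}(\tau):=\int_z^{\gamma z}\sum_{x\in U}\varphi(x)\kappa_\tau(x)
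=\sum_{x\in U}\epsilon_\gamma(x)\varphi(x)e^{\pi i\tr\tau(x,x)},
\]
where $\epsilon_\gamma(x)=\frac12\big(\sgn(x,\gamma z)-\sgn(x,z)\big)$. This is a
Hilbert cusp form of parallel weight $2$. For $g\in\SL_2(k)$ we have
$f_{\gamma,\varphi}|g=f_{\gamma,g^{-1}\varphi}$, where $g$ acts on $\varphi$ by the
Weil representation of $U$.
\end{lem}

\begin{proof}
Integrate term by term. Since $|\cE(t)-\frac12\sgn t|\le e^{-2\pi t^2}$, the series
formed with $\cE-\frac12\sgn$ at either endpoint converges absolutely. It takes the
same value at $z$ and $\gamma z$, and this gives the formula. The transformation law
is the invariance of $\Theta$. If $\epsilon_\gamma(x)\neq0$, then $x$ is nonzero and
orthogonal to a point of $[z,\gamma z]$, so $(x,x)$ is totally positive.
\end{proof}

\section{Base-change classes are theta classes of small level}

We use the following consequence of the doubling method and the Siegel--Weil
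formula. It is due to M{\oe}glin \cite{Moe} when $D$ is split and to Yamana
\cite{Yam1}, \cite[\S\S9--10]{Yam2} in general.

\begin{quote}
($*$) If the partial standard $L$-function of a cuspidal automorphic representation
of the isometry group of $W$ has a pole at $s=1$, then that representation, possibly
twisted by a character trivial on $\SO(W)(\A)$, has a nonzero theta lift to $\HH$.
\end{quote}
Here there is no choice of target, since $D$ is split at the real places and so has
only one Hermitian space of rank one.

\begin{prop}\label{span}
$\cH_\theta=\cH_{\bc}$.
\end{prop}

\begin{proof}
\emph{Step 1: $\cH_\theta$ contains every $\cH_\pi$ to which it is not orthogonal.}
Let $b\in B^\times$. The multiplier of $\hat b$ is totally positive, and we choose
$a\in D^\times$ whose reduced norm is its inverse. Then $\hat ba$ is a rational
symplectic transformation. It preserves $\cD$ and acts on $\Hy^3$ as $b$ does. Hence
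$\cH_\theta$ is stable under $B^\times$.

Now let $T:\cH_\pi\to\cH$ be any $B^\times$-equivariant map. If $\alpha(\cdot,g)$,
with $g\in B^\times(\A_{F,f})$, is an ad\`elic harmonic form in $\pi$, then
$T\alpha(\cdot,g)$ is again an ad\`elic harmonic form, depending equivariantly on
$\alpha$. By multiplicity one, $T$ is a scalar multiple of the inclusion. Apply this
to the orthogonal projection onto $\cH_\theta$. The same argument shows that two
spaces $\cH_\pi$ are equal or orthogonal.

\emph{Step 2: a nonzero pairing.}
Let $\pi$ be of base-change type. Twisting does not change its restriction to
$\G(\A)$, so we may suppose that it is the base change of $\pi_0$. The connected
similitude group of $W$ is $(B^\times\times k^\times)/F^\times$. For one of the two
extensions of $\pi$ to this group, the partial standard $L$-function is the twisted
Asai $L$-function
\[
\zeta_k^S(s)\,L^S(s,\Ad\pi_0\otimes\chi_{F/k}).
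\]
The second factor does not vanish at $s=1$. Restrict to $\SO(W)$, induce to the
isometry group, and apply ($*$) to a constituent. The theta integral is an average
of integrals over translates of $\G(k)\backslash\G(\A)$. Consequently
\[
I(\phi,\Phi)=\int_{\G(k)\backslash\G(\A)}\phi(g)\,\Theta(\omega(g)\Phi)\,dg
\qquad(\phi\in\pi,\ \Phi\in\cS)
\]
is not identically zero.

\emph{Step 3: the archimedean vector.}
We may take $\phi$ in the three-dimensional $\SO(3)$-type that generates $\pi$ at
the complex place, and $\Phi_\infty$ in the corresponding isotypic part of the Fock
model. At a definite place, the invariant vectors are generated under
$\mathfrak{sl}_2$ by the Gaussian. At $v_0$ the Fock space is $\C[X_1,\dots,X_4]$,
and $\mathfrak{sl}_2$ contains operators whose leading terms are multiplication by
$X_1^2+X_2^2+X_3^2$ and by $X_4^2$. By induction on the degree, the isotypic part is
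generated under $\mathfrak{sl}_2$ by the $X_i$ and the $X_iX_4$, for $i\le3$.

The vectors $X_iX_4$ lie in $\mathrm{Lie}(\G)\cdot1$. Since $\pi$ has no
$\SO(3)$-fixed vector, $I$ kills them and their $\HH_\infty$-translates. The $X_i$
are the components of $\kappa_J$. So some $\theta_J(\varphi)$ pairs nontrivially
with $\cH_\pi$. Applying this to $\bar\pi$ and using Step 1, we get
$\cH_{\bc}\subset\cH_\theta$.

\emph{Step 4: the converse.}
Suppose that $\cH_\pi$ pairs nontrivially with a theta class. The pairing is a
holomorphic cusp form of weight $2$ on $\HH$. Choose an irreducible component, and
let $\pi_0$ be a corresponding cuspidal representation of $\GL_2(\A)$. By the
unramified theta correspondence, $\pi$ and the base change of $\pi_0$ have the same
adjoint lift at almost all places. By \cite[Theorem 4.1.2]{Ram} they are twists of
each other.
\end{proof}

We next bound the level of the vectors $\varphi$ that are needed. Where $D_v$ is
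split, fix a lattice $L_v\subset U_v$ stable under $K_v(1)$. For almost all $v$ we
take it unimodular, with $\cL_v=\OO_v^2\otimes L_v$. There is then an integer $c_1$
with the following property:
\begin{equation}\label{witt}
\parbox{.85\textwidth}{if $x,y\in L_v$ are primitive, $(x,x)=(y,y)$ and $x\equiv
y\bmod c_1NL_v$, then $y\in K_v(N)x$.}
\end{equation}
For almost all $v$ this follows from Witt's theorem and Hensel's lemma. At each of
the others it follows from the implicit function theorem and compactness, because
$\mathrm{Lie}(\G)x=x^\perp$ for $x\ne0$.

\begin{lem}\label{local}
Let $v$ be a finite place.
\begin{itemize}
\item[(i)] If $D_v$ is split, then $\cS_v^{K_v(N)}$ lies in the span of the
$\HH(k_v)$-translates of the functions $1_{x+c_1NL_v}$, for $x\in L_v$.
\item[(ii)] If $D_v$ is a division algebra, then $\cS_v^{K_v(N)}$ is fixed by
$\rho(N^2\cL_v)$.
\end{itemize}
\end{lem}

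\begin{proof}
(i) After subtracting a multiple of a dilate of $1_{L_v}$, an invariant function is
a finite sum of dilates of invariant functions supported on primitive vectors. By
\eqref{witt}, such a function depends only on $(y,y)$ on the primitive vectors $y$
of a coset $x+c_1NL_v$. By Fourier expansion it is there a combination of the
functions $\psi(b(y,y)/2)$. The set of these $y$ is either the whole coset or
$L_v\smallsetminus\varpi_vL_v$, and (i) follows.

(ii) We may suppose that $K_v(N_0)$ fixes the finite-dimensional space of
$\rho(\cL_v)$-invariants. Decompose $\varphi\in\cS_v^{K_v(N)}$ under $\rho(\cL_v)$.
Each component has the form $\rho(w)\varphi'$, with $w\in W_v$ and $\varphi'$ fixed
by $\rho(\cL_v)$. If $g\in K_v(N)$ and $gw-w\in\cL_v$, then $g$ fixes this
component. It also multiplies it by $\psi(\pm\frac12\langle w,gw\rangle)$.

For a nonzero component, take $g=\exp X$ with $|X|\le c_2\min(|N|_v,|w|^{-1})$,
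where $c_2>0$ is a small constant. We find that $|\langle w,Xw\rangle|_v\ll1$ for
all such $X$. On the other hand, $\mathrm{Lie}(\G)$ contains the maps $X_u:x\mapsto
\mathsf h(x,u)u$, and
\[
\langle X_uw,w\rangle=-2\,\mathrm{nrd}\,\mathsf h(w,u).
\]
As $D_v$ is a division algebra, this is nonzero for some $u$ whenever $w\neq0$. By
compactness, $\max_{|X|\le1}|\langle w,Xw\rangle|_v\gg|w|^2$. Hence
$|w|\ll|N|_v^{-1/2}$, which gives (ii) once $N_0$ is sufficiently divisible.
\end{proof}

\begin{cor}\label{test}
Let $N\mid N'$, and let $\cT\subset\cS_f^{K(N')}$ be a subspace whose
$\HH(\A_f)$-translates span a space containing $\cS_f^{K(N)}$. If $c\in H_1(M(N'))$
annihilates $\theta_J(\varphi)$ for all $J\in\cD$ and $\varphi\in\cT$, then $c$
annihilates the pullback of $H^1_{\bc}(M(N))$.
\end{cor}

\begin{proof}
By Proposition \ref{span} and averaging, $H^1_{\bc}(M(N))$ is spanned by the
$\theta_J(\varphi)$ with $\varphi\in\cS_f^{K(N)}$. By strong approximation, every
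$\HH(\A_f)$-translate of a vector is an $\HH(k)$-translate. Finally, for
$g\in\HH(k)$, the form $\theta_J(g\varphi)$ is a multiple of
$\theta_{g^{-1}Jg}(\varphi)$.
\end{proof}

\section{The case with totally geodesic surfaces}\label{sec:split}

Suppose that $D$ is split, so that $W=k^2\otimes U$. We prove the bounds of Theorem
\ref{geodesic}, and with them Theorem \ref{main} in this case. Take the $L_v$ to be
the completions of an even lattice $L\subset U$, stable under the $\hat b$ for
$b\in\OO_B$, and let $L^\#$ be its dual.

\subsection{Special cycles}
A vector $x\in U$ of totally positive norm gives a closed co-oriented geodesic
surface $Z(x)=\Gamma(N)_x\backslash x^\perp$ in $M(N)$. For $\gamma\in\Gamma(N)$ and
generic $z$, the sum of $\epsilon_\gamma$ over $\Gamma(N)x$ is the intersection
number $\gamma\cdot Z(x)$. Thus
\begin{equation}\label{KMseries}
f_{\gamma,\varphi}(\tau)=\sum_{x\bmod\Gamma(N)}\varphi(x)\,\big(\gamma\cdot
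Z(x)\big)\,e^{\pi i\tr\tau(x,x)} .
\end{equation}
The stabilizer of $x$ is simply connected and is noncompact at $v_0$. The Hasse
principle and strong approximation for it give $U\cap K(N)x=\Gamma(N)x$. So
$\gamma\cdot Z(x)$ is a coefficient of \eqref{KMseries} for a suitable $\varphi$
independent of $\gamma$. By Proposition \ref{span}, $Z(x)\in H_2^{\bc}(M(N))$.

\begin{lem}\label{sturm}
The space $H_2^{\bc}(M(N))$ is spanned by the $Z(x)$ with $x\in C^{-1}L^\#$ and
$\tr(x,x)\ll N$.
\end{lem}

\begin{proof}
Put $n=c_1N$, and let $\cT$ be the space of $K(N)$-invariant functions on
$L^\#/nL$. By Lemma \ref{local}(i) and averaging, Corollary \ref{test} applies to
$\cT$. So it suffices to show that if a loop $\gamma$ has intersection number zero
with the stated surfaces, then $f_{\gamma,\varphi}=0$ for all $\varphi\in\cT$.

For the rescaled form $(\ ,\ )/n$, the lattice $nL$ is even, with dual $L^\#$. Hence
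\[
f(\tau)=\big(\varphi\mapsto f_{\gamma,\varphi}(\tau/n)\big)\in\cT^*
\]
is a cusp form for a unitary representation of $\SL_2(\OO)$. We now follow Siegel's
classical argument. The function $\Nm(\eta)\|f(\tau)\|$ attains its maximum at a
point $g\tau_*$. Here $g$ lies in a fixed finite subset of $\SL_2(k)$, and all the
imaginary parts of $\tau_*$ are at least a fixed $\eta_1>0$. By the Iwasawa
decomposition of $\SL_2(\A_f)$, the functions in $g^{-1}\cT$ are supported in
$C^{-1}L^\#$.

Suppose that $\gamma\cdot Z(x)=0$ for all $x$ in this lattice with $\tr(x,x)<Tn$. By
\eqref{KMseries}, the function $e^{-\pi iTw}(f|g)(\tau_*+(w,\dots,w))$ is then
bounded and holomorphic on $\mathrm{Im}\,w\ge-\eta_1/2$. The maximum principle gives
\[
\|(f|g)(\tau_*)\|\le2^de^{-\pi T\eta_1/2}\,\|(f|g)(\tau_*)\|.
\]
For a large constant $T$ this forces $f=0$.
\end{proof}

\subsection{Proof of Theorem \ref{geodesic}}
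Let $x$ be as in Lemma \ref{sturm}. The area of $\Gamma(1)_x\backslash x^\perp$ is
at most a constant times the number of $y\in\Gamma(1)x$ for which $y^\perp$ meets a
fixed compact set. These $y$ satisfy $(y,y)=(x,x)$, lie in a fixed lattice, and have
size $\ll N^{1/2}$ at all real places. Use an orthogonal basis whose first two
vectors span a totally positive plane. There are $\ll N^d$ choices for the last two
coordinates of $y$, and then $\ll_\eps N^\eps$ for the first two, by the divisor
bound. So this area is $\ll_\eps N^{d+\eps}$.

At each $v\mid N$, rescale $x$ to be primitive. By \eqref{witt} and Hensel's lemma,
its $K(1)$-orbit in $L/NL$ then has $\gg_\eps N^{3d-\eps}$ elements. Therefore
$[\Gamma(1)_x:\Gamma(N)_x]\ll_\eps N^{3d+\eps}$, and $Z(x)$ has area $\ll_\eps
N^{4d+\eps}$. This proves (i).

For (ii), cover $M$ by $M(N)$ with $N\ll V$. The image of $Z(x)$ is a multiple of
the surface $(\Gamma(1)_x\cap\pi_1M)\backslash x^\perp$, whose area is $\ll_\eps
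VN^{d+\eps}$. \qed

\section{The case without totally geodesic surfaces}

Now suppose that $D$ is a division algebra.

\subsection{Outline of the proof of Theorem \ref{main}}
We construct finitely many quadratic forms $q_J$ that detect base-change classes
(Lemma \ref{sample}). On a certain coset of loops we express $q_J$ through values of
Hilbert modular forms at a CM point (\S\ref{ss:admissible}--\S\ref{ss:CM}). This
controls its denominators and conjugates (Proposition \ref{values}). We then pass
from that coset to all loops and apply Lemma \ref{criterion}.

Put $\Lambda=N^2\cL$, and let $\cT\subset\cS_f$ be the space fixed by
$\rho(\Lambda)$. It is finite-dimensional, stable under the norm one group
$\OO_D^1$, and irreducible under $\rho(\Lambda^\perp)$. We may assume that
$N_0\cL^\perp\subset2\cL$. Then every $g\in K(N^5)$ satisfies
$(g-1)\Lambda^\perp\subset2\Lambda$, and so acts on $\cT$ by a scalar. This scalar
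is $1$, since we may assume that $K(N_0)$ fixes the nonzero subspace of
$\rho(\cL)$-invariants. By Lemma \ref{local}, Corollary \ref{test} applies to $\cT$
with $N'=N^5$. For $c\in H_1(M(N^5),\R)$ define
\[
q_J(c)=\sum_\varphi\Big|\int_c\theta_J(\varphi)\Big|^2,
\]
the sum being over an orthonormal basis of $\cT$.

Call $J\in\cD$ a \emph{CM point} if $J=\iota/\sqrt\Delta$, where $\iota\in\OO_D$ and
$\iota^2=-\Delta$ with $\Delta\in\OO$ totally positive. Such points are dense in
$\cD$.

\begin{lem}\label{sample}
There is a finite set $\mathcal J$ of CM points, independent of $N$, such that any
$c$ with $q_J(c)=0$ for all $J\in\mathcal J$ annihilates the pullback of
$H^1_{\bc}(M(N))$.
\end{lem}

\begin{proof}
By \S\ref{ss:theta}, if $J$ corresponds to $\tau$ then
$q_J(c)=\Nm(\eta)^2\|f(\tau)\|^2$ for a holomorphic function $f$ with values in
$\cT^*$. This quantity is invariant under the cocompact group $\OO_D^1$. Let $S^2$
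be its maximum. By Cauchy's estimate the derivatives of $f$ are $O(S)$ on a fixed
compact convex set containing a fundamental domain, with a constant independent of
$N$ and $c$. If $f$ vanishes on a sufficiently fine net in that set, then $S\le
S/2$. So $f=0$, and Corollary \ref{test} applies.
\end{proof}

Until \S\ref{ss:end} we fix $J=\iota/\sqrt\Delta\in\mathcal J$ and write $q=q_J$.

\subsection{Admissible loops}\label{ss:admissible}
For $\gamma\in\Gamma(N)$, $\gamma\neq1$, put
\[
j=\widehat{\gamma-\bar\gamma}\in\mathrm{End}_D(W),\qquad
\delta=j^2=\Nm_{F/k}\big(\mathrm{trd}(\gamma)^2-4\big)\in\OO .
\]
The endomorphism $j$ is self-adjoint, commutes with $\gamma$, and preserves $\cL$.
The number $\delta$ is totally positive, and $\Nm\delta\ll e^{2\len\gamma}$, where
$\len\gamma$ is the translation length.

Fix a pure quaternion $X\in\OO_B$ such that $\Nm_{F/k}(X^2)$ is a nonsquare at every
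place $v$ where $D$ ramifies. By weak approximation it is enough to find $X$
locally. If $v$ splits in $F$, then $B$ is split at one of the two places above $v$,
and there $X^2$ can be prescribed freely. If there is a single place $w$ above $v$,
some element of $F_w$ has nonsquare norm. It is then a nonsquare itself, and hence
is the square of a pure quaternion.

Call $\gamma\in\Gamma(N^5)$ \emph{admissible} if $\gamma\equiv1+N^5X\bmod N^6$. By
strong approximation the admissible elements form a coset of $\Gamma(N^6)$. For them
\[
\delta\in N^{20}\big(16\,\Nm_{F/k}(X^2)+N\OO\big).
\]
Taking $N_0$ sufficiently divisible, we conclude that $k(\sqrt\delta)$ is a field
splitting $D$, and that
\begin{equation}\label{valdelta}
20\,v(N)\le v(\delta)\le21\,v(N)\qquad\text{for all }v\mid N .
\end{equation}

\begin{lem}\label{realform}
Let $\gamma$ be admissible and let $\ell$ be a prime. There are $s\in
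D[j]\subset\mathrm{End}_k(W)$ and a positive integer $m$ such that
\[
s^2=1,\quad s\iota=-\iota s,\quad ms\cL\subset\cL,\quad m\ll\Nm\delta,\quad
v_\ell(m)\le v_\ell(C\,\Nm\delta).
\]
\end{lem}

\begin{proof}
Since $k(\sqrt\delta)$ splits $D$, there is a pure $p\in D$ with $p^2=\delta$. There
are finitely many conjugacy classes of maximal orders, so we may take $p\in
C^{-1}\OO_D$. As $\OO_D^1$ is cocompact in $\HH_\infty$, a further conjugation makes
$p$ of size $\ll\delta_v^{1/2}$ at every real place $v$.

Write $p=p_0+p_1$, where $p_0\in k\iota$ and $p_1$ anticommutes with $\iota$. Then
$p_1^2=\delta-p_0^2$ is totally positive. Put
\[
s=(j-p_0)\,p_1/p_1^2 .
\]
Then $s$ anticommutes with $\iota$, and $s^2=(j-p_0)(j+p_0)/p_1^2=1$. We may take
$m=\Nm(C^2p_1^2)\ll\Nm\delta$.

It remains to control $p_1^2$ above $\ell$. The equation $p_1^2=0$ defines a pair of
lines in the projective plane of pure quaternions over $\bar k$. The orbits of
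$\mathrm{PGL}_2$ on this plane are a smooth conic and its complement, and $D^\times$
is Zariski dense. So we can fix $g_0,\dots,g_{2d}\in D^\times$ such that no three of
the quadratic forms $P_a(p)=((g_apg_a^{-1})_1)^2$ have a common nonzero root. By the
Nullstellensatz, at each finite place $v$ at most two of the indices $a$ violate
$|P_a(p)|_v\ge|C\,p^2|_v$. There are at most $d$ places above $\ell$, so one index
works for all of them. Replace $p$ by the corresponding $g_apg_a^{-1}$.
\end{proof}

\subsection{Periods as values of modular forms}
Keep $\gamma,s,m$ as in Lemma \ref{realform}, and let $U\subset W$ be the fixed
space of $s$. Since $s$ is a pure element of the quaternion algebra $D[j]$, its
adjoint is $-s$. So $W=U\oplus\iota U$ is a decomposition into rational Lagrangians.
Both are stable under $\gamma$, although not under $\G$. Give $U$ the quadratic form
$(x,y)=\langle x,\iota y\rangle$, and realize $\cS$ on $U(\A)$ with the self-dual
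measures. Put $\tau_0=i/\sqrt\Delta\in(\Hy^2)^d$.

\begin{lem}\label{transfer}
The space $U$ and the element $\gamma$ satisfy the hypotheses of Lemma \ref{period}.
Every $\varphi\in\cT$ is a $\gamma$-invariant function on $U(\A_f)$, and
\[
\Big|\int_\gamma\theta_J(\varphi)\Big|=\Nm(\Delta)^{-1/2}\,
|f_{\gamma,\varphi}(\tau_0)| .
\]
\end{lem}

\begin{proof}
We compare $s$ with the element $s_0$ of \S\ref{ss:theta}. The algebra
$D[j]\otimes\R$ is a product of $2d$ copies of $M_2(\R)$. In each factor, $s$ and
$s_0$ are reflections anticommuting with $J$. Hence $s=us_0u^{-1}$, where $u$ is a
product of rotations $\exp(tJ)$, one in each factor. The map $u$ is symplectic,
commutes with $J$ and $\gamma$, and carries $U_{s_0}$ isometrically to $U\otimes\R$.
This proves the first assertion. The unitary passage from the model on $U_{s_0}$ to
the model on $U\otimes\R$ is the Weil operator of $u^{-1}$, followed by transport of
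functions along $u$.

The eigenspaces of $j$ split $U_{s_0}$ into $2d$ planes. One is spanned by the axis
of $\gamma$, because $\gamma-\bar\gamma$ acts on $\Hy^3$ as the half-turn about that
axis. The others are positive definite. The element $u$ lies in the product of the
groups $\SL_2(\R)$ dual to the orthogonal groups of these planes, so its Weil
operator commutes with $\gamma$. Thus $\gamma$ acts linearly in the model on
$U\otimes\R$. It also preserves $\Theta$, so it acts linearly on functions on
$U(\A_f)$. This proves the second assertion.

Let $z$ lie on the axis, with unit tangent vector $z'$ along it. The value of
$\kappa_J$ on $z'$ is
\[
\sqrt2\,(x,z')_J\,e^{-\pi(x,x)_J-2\pi(x,z)_J^2}.
\]
This is a product over the planes of Gaussians, with one linear factor in the
indefinite plane. It is therefore an eigenvector of $u$, with an eigenvalue
independent of $z$. So along the axis, $\kappa_J$ is a constant of modulus one times
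the Kudla--Millson form of $U\otimes\R$ for $(\ ,\ )_J=\tr\big((\ ,\
)/\sqrt\Delta\big)$. In the notation \eqref{kappatau} the latter form is
$\kappa_{\tau_0}$. Passing to the measure that is self-dual for $(\ ,\ )$ introduces
the factor $\Nm(\Delta)^{-1/2}$.
\end{proof}

\subsection{Values at a CM point}\label{ss:CM}
The abelian variety attached to $\tau_0$ has complex multiplication. It therefore
has a model over a number field with good reduction everywhere, and we may assume
that the top exterior power of its module of invariant differentials is free. The
$q$-expansion principle \cite[Chapter I]{Katz}, \cite{DP} now gives the following.
There is $\Omega\in\C^\times$ such that, if $P$ is a cusp form for $\SL_2(\OO)$ of
even parallel weight $w$ whose Fourier coefficients are integers of a number field,
then $P(\tau_0)/\Omega^w$ is an algebraic integer. Moreover
\[
\big(P(\tau_0)/\Omega^w\big)^\sigma=P^\sigma(\tau_\sigma)/\Omega_\sigma^w
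\qquad(\sigma\in\mathrm{Aut}(\C)),
\]
where $P^\sigma$ has the conjugate coefficients, and $(\tau_\sigma,\Omega_\sigma)$
lies in a finite set independent of $P$.

Let $f$ be a cusp form of weight $2$ and of any level, and suppose that all its
translates $f|g$, $g\in\SL_2(\OO)$, have coefficients that are integers of a number
field. Applying the above to the coefficients of $\prod(T-f|g)$, taken over the
distinct translates, we find:
\begin{equation}\label{CMvalue}
\parbox{.85\textwidth}{$f(\tau_0)/\Omega^2$ is an algebraic integer, and each of its
conjugates has the form $(f|g)^\sigma(\tau_\sigma)/\Omega_\sigma^2$.}
\end{equation}
Note that $\Omega$ depends only on $k$ and $\Delta$, and not on $\gamma$.

\begin{prop}\label{values}
If $\gamma$ is admissible, then $(\Nm\delta)^Cq(\gamma)/|\Omega|^4$ is an algebraic
integer, and all conjugates of $q(\gamma)/|\Omega|^4$ are $\ll e^{C\len\gamma}$.
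\end{prop}

\begin{proof}
Fix a prime $\ell$, and take $s,m,U$ as above. Put $L=U\cap\Lambda$ and $A=L^\#/L$.
The lattice $L$ is even, and
\[
2m\Delta\Lambda\subset L\oplus\iota L\subset\Lambda\subset\Lambda^\perp\subset
L^\#\oplus\iota L^\# .
\]
So $|A|$ divides $(Nm)^C$, once $N_0$ is sufficiently divisible.

The vectors fixed by $\rho(L\oplus\iota L)$ are the functions on $A$. The indicator
functions $e_\mu$ of the cosets have squared norm $|A|^{-1/2}$. The orthogonal
projector $\Pi$ onto $\cT$ is the average of $\rho$ over $\Lambda/(L\oplus\iota L)$.
This group has order dividing $|A|^2$, and it acts by monomial matrices whose
nonzero entries are roots of unity. By Lemma \ref{transfer},
\begin{equation}\label{qformula}
q(\gamma)=\Nm(\Delta)^{-1}|A|^{1/2}\sum_{\mu\in A}|f_{\gamma,\Pi e_\mu}(\tau_0)|^2 .
\end{equation}

The group $\SL_2(\OO)$ acts on functions on $A$ through the Weil representation of
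$U$. Each element of $\SL_2(\widehat\OO)$ is a product of upper triangular elements
and three Weyl elements. The former act by monomial matrices with roots of unity as
nonzero entries. The entries of the latter are roots of unity divided by
$|A|^{1/2}$. Hence, for $\varphi=2|A|^4\Pi e_\mu$ and $g\in\SL_2(\OO)$, the values
of $g^{-1}\varphi$ are twice cyclotomic integers, with conjugates $\ll|A|^C$.

By Lemma \ref{period}, \eqref{CMvalue} applies to $f_{\gamma,\varphi}$. With
\eqref{qformula} it shows that $\Nm(\Delta)|A|^8\cdot4\,q(\gamma)/|\Omega|^4$ is an
algebraic integer. By Lemma \ref{realform} and \eqref{valdelta}, the number
$(\Nm\delta)^Cq(\gamma)/|\Omega|^4$ is therefore integral above $\ell$. The exponent
does not depend on $\ell$, so the first assertion follows.

For the conjugates, \eqref{CMvalue} reduces us to bounding
\[
\Sigma=\sum_{x\in L^\#}|\epsilon_\gamma(x)|\,e^{-c_3\tr(x,x)}
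\]
for a fixed $c_3>0$. We take the base point of $\epsilon_\gamma$ on the axis. For
$z\in\Hy^3$, let $\vartheta_z$ be the reflection of $U_{s_0}$ in $z$, extended
$D$-linearly to $W\otimes\R$, and put $|x|_z^2=\tr\langle x,J\vartheta_zx\rangle$.
These Euclidean norms form a $\G_\infty$-equivariant family. Since $\Gamma(1)$ is
cocompact and preserves $\cL$, we have, uniformly in $z$,
\[
\sum_{x\in|A|^{-1}\cL}e^{-c_4|x|_z^2}\ll_{c_4}|A|^{8d}.
\]
If $z$ is on the axis, the map $u$ of Lemma \ref{transfer} preserves $|\cdot|_z$. If
$\epsilon_\gamma(x)\ne0$, then $x$ is orthogonal to $uz$ for some $z$ in a fixed
segment of the axis of length $\len\gamma$, and so $\tr(x,x)\gg|x|_z^2$. The norms
attached to points at distance at most $1$ are comparable, and
$L^\#\subset|A|^{-1}\cL$. Hence $\Sigma\ll(1+\len\gamma)|A|^{8d}$. Finally,
$|A|\ll(\Nm\delta)^C\ll e^{2C\len\gamma}$.
\end{proof}

\subsection{Denominator avoidance and the end of the proof}\label{ss:end}
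Put $M'=M(N^6)$. Let $\beta$ be the symmetric bilinear form on $H_1(M(N^5),\R)$ with
$\beta[c]:=\beta(c,c)=q(c)/|\Omega|^4$, and pull it back to $M'$. For admissible
$\gamma$ and $\gamma_1,\gamma_2\in\Gamma(N^6)$ we have
\begin{equation}\label{polar}
2\beta(\gamma_1,\gamma_2)=\beta[\gamma\gamma_1\gamma_2]-\beta[\gamma\gamma_1]
-\beta[\gamma\gamma_2]+\beta[\gamma],
\end{equation}
and the four loops on the right are admissible.

\emph{The form $N^C\beta$ takes algebraic integer values on $H_1(M',\Z)$.}
Above a prime $\ell\mid N$, this follows from Proposition \ref{values},
\eqref{valdelta} and \eqref{polar}. Let $\ell\nmid N$. We may assume that $\ell\ge5$
and that $F$ and $B$ are unramified above $\ell$. By strong approximation there is
an admissible $\gamma$ whose reduced trace is divisible by $\ell$. For
$\gamma_1,\gamma_2\in\Gamma(\ell N^6)$, the four values of $\delta$ in \eqref{polar}
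are then prime to $\ell$, so $\beta(\gamma_1,\gamma_2)$ is integral above $\ell$.
But $\Gamma(\ell N^6)$ surjects onto $H_1(M',\Z)$, because $\Gamma(N^6)/\Gamma(\ell
N^6)=\SL_2(\OO_F/\ell)$ is perfect.

\emph{The conjugates of $\beta[c]$ are $\ll N^C\|c\|^2$.}
Congruence manifolds have a uniform spectral gap on functions, by \cite{GJ} and the
Jacquet--Langlands correspondence. By Buser's inequality \cite{Bus} they have a
uniform Cheeger constant, so $M'$ has diameter $O(\log N)$. Choose a shortest-path
spanning tree in its $1$-skeleton. The remaining edges $e$ give elements
$\gamma_e\in\Gamma(N^6)$ that move a base point by $O(\log N)$. The admissible coset
also contains such an element. By Proposition \ref{values} and \eqref{polar}, all
conjugates of $\beta(\gamma_e,\gamma_{e'})$ are $\ll N^C$. A real cycle $\sum c_ee$
is homologous to $\sum c_e\gamma_e$, and the claim follows by Cauchy--Schwarz.

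We can now apply Lemma \ref{criterion} on $M'$ to the forms $N^C\beta$ attached to
the points $J\in\mathcal J$. It gives surfaces of genus $\ll N^C$ that span a
subspace $Z^\perp\subset H_2(M',\R)$. By Proposition \ref{span} this subspace lies
in $H_2^{\bc}(M')$. By Lemma \ref{sample} it contains the pullback of
$H_2^{\bc}(M(N))$. Given a congruence cover $M$, choose $N\ll V$ such that $M(N)$
covers $M$. The images in $M$ of our surfaces span $H_2^{\bc}(M)$ and have genus
$\ll V^C$. Together with \S\ref{sec:split}, this proves Theorem \ref{main}. \qed

\end{document}
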